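\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}

\title{\bf Perfect Cloaking of Elastic Waves by a Regular Lining}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider cloaking for time-harmonic elastic waves in $\R^3$, where changes of variables lead out of the class of classical elastic media. We show that, at any prescribed frequency, a spherical shell of any thickness can nevertheless be filled with a classical medium that is a perfect cloak. The stiffness tensor has all the major and minor symmetries, the density is a scalar, and both are real, measurable, bounded and uniformly positive. No incident wave is scattered, whatever the cloaked region contains. We first construct an ideal lining with finitely many degrees of freedom in each Whitney cube, and then give an exact finite realization of it.
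\end{abstract}

\section{Introduction}

A \emph{perfect cloak} is a layer of material which, together with anything placed inside it, scatters no incident wave. Such layers were found for electrostatics by Greenleaf {\it et al.} \cite{GLU} and for electromagnetism by Pendry {\it et al.} \cite{PSS}; see also Leonhardt \cite{Leo}. They come from singular changes of variables, and their material parameters degenerate. Regularizing the change of variables gives regular media, but only approximate cloaks \cite{KSVW,KOVW}.

Our subject is the cloaking of elastic waves, where there is a second difficulty. Milton, Briane and Willis \cite{MBW} showed that the equations of elastodynamics do not keep their form under a change of variables. The transformed medium has Willis couplings and a matrix density, or else a stiffness tensor without the minor symmetries \cite{BGM,NS}. Yavari and Golgoon \cite{YG} proved that exact transformation cloaking is impossible within classical linear elasticity. The regularized schemes of \cite{HL,AAHWY,CDGH} are approximate. This leaves the question whether a classical elastic medium can be a perfect cloak by some other mechanism.

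In this work we show that it can, in three dimensions and at any one frequency, and that no singular parameter is needed. To our knowledge, no exact cloak made of classical elastic materials was known.

Our two steps parallel those of Li, Liu and Sun \cite{LLS} in approximate acoustic cloaking, whose terminology we adopt. They first isolate the cloaked region by an ideal, sound-hard lining, and then replace that lining by a \emph{finite realization} made of regular material. We use a different class of ideal linings, which we call networks, and carry out both steps without error. A piece of material wrapped in a network acts on its surroundings through finitely many variables, so its unwanted effects can be cancelled exactly. Each replacement leaves a remainder of the same ideal kind in a smaller volume. We iterate, and the bounds on the material do not deteriorate.

Several ideas are borrowed. Camar-Eddine and Seppecher \cite{CS} showed that high-contrast elastic media approximate very general quadratic energies, and we use the synthesis of spring networks from \cite{CS,GMO}. The use of internal resonators follows Milton and Seppecher \cite{MS}. These works concern limits of unbounded contrast, or ideal springs and finitely many terminals, whereas we must match infinitely many waves with bounded contrast. The local bases in Section 3 are those of Babu\v{s}ka and Lipton \cite{BL}, and we estimate them by a determinant argument in the spirit of \cite{CM,LW}.

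We assess the cloak by the whole displacement field outside it. This covers both boundary and scattering measurements. We note in passing that distinct bounded measurable conductivities with equal boundary data were recently constructed in \cite{OAI,CJLT}. Those constructions are not used here.

Section 2 states the result and introduces networks. Section 3 constructs a perfect cloak with an ideal lining, and Section 4 gives its finite realization. Section 5 discusses the scope of the result.

\section{Elastic media and cloaking construction}

Let $e(u)$ be the symmetric gradient of a displacement $u$. A medium $\{\sC,\varrho\}$ is \emph{regular} if it is real and measurable, $\sC_{ijkl}=\sC_{jikl}=\sC_{klij}$, and for some $c>0$
\[
c|e|^2\le \sC e:e\le c^{-1}|e|^2,\qquad c\le\varrho\le c^{-1}
\]
for all symmetric matrices $e$. The \emph{background} is a constant isotropic regular medium $\{\sC_0,1\}$. Waves of frequency $\omega$ satisfy
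\begin{equation}\label{eq:navier}
\nabla\cdot(\sC e(u))+\omega^2\varrho u=0
\end{equation}
in the weak sense given by
\[
\cL_G(u,v)=\int_G \sC e(u):e(v)-\omega^2\varrho\,u\cdot v .
\]
We use one letter for a quadratic form, its bilinear form and its operator. Fix $\omega>0$ and concentric balls $D\Subset\Omega$. Throughout, $B$ is any larger concentric ball.

\begin{thm}\label{thm:main}
There is a regular medium, equal to the background outside $\Omega\setminus\bar D$, with the following property. For every solution $U\in H^1(B)$ of the background equation, \eqref{eq:navier} has a solution $u\in H^1(B)$ with
\begin{equation}\label{eq:perfect}
u=U\ \ \mbox{in }B\setminus\Omega,\qquad u=0\ \ \mbox{in }D.
\end{equation}
\end{thm}

\begin{cor}
Put any bounded, possibly complex, coefficients and any $L^2$ force in $D$. Let $u'\in H^1_{loc}(\R^3)$ solve the resulting equation. Suppose that $u'-U'$ satisfies the Kupradze radiation condition for an entire background solution $U'$. Then $u'=U'$ outside $\Omega$.
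\end{cor}

\begin{proof}
Let $U$ be a column of the outgoing fundamental solution with pole $x\notin\bar B$. Apply the theorem to its real and imaginary parts. Since $u=0$ in $D$, Betti's identity for $u$ and $u'$ has no contribution from $D$. Hence $\int_{\partial B}(\mathcal Tu'\cdot U-\mathcal TU\cdot u')=0$, where $\mathcal T$ is the traction. The same holds with $U'$ in place of $u'$. The representation formula gives $(u'-U')(x)=0$.
\end{proof}

We now describe the ideal linings. The \emph{Whitney cubes} of an open set $\cO$ are the maximal dyadic cubes $Q$ whose side $\ell(Q)$ satisfies $100\,\ell(Q)\le\operatorname{dist}(Q,\cO^c)$. Let $Q^k$ be the union of the cubes reached from $Q$ in at most $k$ steps between touching cubes. Fix the usual smooth partition of unity $\chi_Q$, with $\chi_Q=1$ on $\frac12Q$ and support in $\frac98Q$. Let $\cR$ be the six-dimensional space of infinitesimal rigid motions, and let $R_Q=R_Qu$ be the $L^2(\frac12Q)$ projection of $u$ onto $\cR$. Put
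\[
\|R\|_Q^2=\ell(Q)^{-2}\int_Q|R|^2,\qquad
Iu=\sum_Q\chi_QR_Q\ \mbox{ in }\cO,\quad Iu=u\ \mbox{ elsewhere}.
\]
Korn's inequality gives the following estimates and their local versions:
\begin{equation}\label{eq:korn}
\begin{gathered}
\sum_Q\|\nabla(\chi_Q(u-R_Q))\|_{L^2}^2\le C\int_{\cO}|e(u)|^2,\\
c\int_{\cO}|e(Iu)|^2\le\sum_{Q\cap Q'\ne\emptyset}\|R_Q-R_{Q'}\|_Q^2\le C\int_{\cO}|e(u)|^2 .
\end{gathered}
\end{equation}
Thus $I$ is a bounded projection and $u-Iu\in H^1_0(\cO)$. The $R_Q$ can be changed by any sequence that is square summable in the norms $\|\cdot\|_Q$, without changing $u$ outside $\cO$. This lets us make infinitely many uniformly bounded local changes at once.

Give each cube the variables $z_Q=(R_Q,\zeta_Q)$, where $\zeta_Q$ is an auxiliary vector and $\sum|\zeta_Q|^2<\infty$. On $Q^k$ set
\[
|z^\circ|^2=\sum_{Q'\subset Q^k}\big(\|R_{Q'}-R_Q\|_Q^2+|\zeta_{Q'}|^2\big),\qquad |z|^2=|z^\circ|^2+\|R_Q\|_Q^2,
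\]
and write $\epsilon=\omega^2\ell(Q)^2$. A \emph{network} on $\cO\subset\Omega$ is a form
\begin{equation}\label{eq:net}
\mathcal N=\sum_Q\Big(E_Q+m_Q-\omega^2\int_Q|R_Q|^2\Big).
\end{equation}
Here, for some constants $k$ and $\Lambda$, we require that $\dim\zeta_Q\le\Lambda$ and that $E_Q,m_Q$ are quadratic forms in the variables of $Q^k$ with
\[
\Lambda^{-1}|z^\circ|^2\le E_Q\le\Lambda|z^\circ|^2,\qquad
|m_Q|\le\Lambda\big(\epsilon|z^\circ||z|+\epsilon^2|z|^2\big).
\]
We call the $E_Q$ \emph{static} terms and the $m_Q$ \emph{minor} terms. Three observations will be used to recognize networks.
\begin{itemize}
\item[(a)] In place of the lower bound, it suffices that $E_Q\ge0$ and that each $|\zeta_Q|^2$, and each $\|R_Q-R_{Q'}\|_Q^2$ for touching cubes, is uniformly controlled by nearby static terms. One then shares small multiples of these among neighbours.
\item[(b)] Let a field $\tilde u$ depend linearly and boundedly on nearby variables, and equal $R_Q$ when $z^\circ=0$. Then $\omega^2\int_G(|\tilde u|^2-|R_Q|^2)$ is minor for $G\subset Q$. In particular the background form $\cL_{\cO}(Iu)$ is a network.
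\item[(c)] Since $\omega>0$, any form in finitely many variables from one component of $\cO$ is minor, once $k$ and $\Lambda$ are enlarged.
\end{itemize}

We also need an intermediate class. Let $N$ be a large power of two, let $\theta=(\log N)^3$, and let $\Theta=\operatorname{diag}(e^{-\sqrt m})_{m\ge1}$ on $\ell^2$. An \emph{extended network} is a form
\begin{equation}\label{eq:ext}
\mathcal N+\sum_i|y_i|^2+\sum_{i,j}\langle X_{ij}\Theta^\theta y_i,\Theta^\theta y_j\rangle,\qquad \|X_{ij}\|\le1 .
\end{equation}
Each \emph{input} $y_i\in\ell^2$ belongs to a cube, and no cube has more than $N^3$ inputs. We require $X_{ij}=0$ unless the two cubes are within $k_0$ steps, where $k_0$ is independent of $N$. An input is either a free variable or a \emph{reading} $(t,0,0,\dots)$, where $t$ is linear in the variables of $Q^k$ and $|t|\le\Lambda(|z^\circ|+\epsilon|z|)$. For large $N$, the last sum in \eqref{eq:ext} is at most $\frac12\sum|y_i|^2$ in modulus.

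A \emph{device} consists of a network on $\cO$, possibly extended, and a regular medium on $B\setminus\cO$ which is the background outside $\Omega\setminus\bar D$. Its form $a$ is the sum of the network and $\cL_{B\setminus\cO}$. A \emph{state} consists of $u\in H^1(B)$ and the auxiliary and free variables. It is a \emph{solution} if it is $a$-orthogonal to all states whose displacement is in $H^1_0(B)$. We normalize solutions by $u=Iu$. The device is \emph{perfect} if $\cO\cap D=\emptyset$ and, for every $U$, it has a solution satisfying \eqref{eq:perfect}. Theorem~\ref{thm:main} asks for a perfect device with $\cO=\emptyset$.

\begin{lem}\label{lem:limit}
Consider perfect devices on decreasing sets $\cO_j$, with uniform bounds for their media and networks. Let $Z_j$ be a union of cubes of $\cO_j$ containing all inputs, with $Z_{j+1}\subset Z_j$ and $|Z_j|\to0$. Suppose that after step $j$ the medium and the solutions do not change outside $Z_j$, and neither do the network terms involving only cubes outside $Z_j$. Then the limit device is perfect.
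\end{lem}

\begin{proof}
Let $x_j$ be the solutions for a given $U$, with displacements $u_j$. The minor terms of small cubes are absorbed by the static terms and $\|u_j\|_{L^2}^2$. The remaining minor terms are finite in number and eventually do not change. By \eqref{eq:korn} and Korn's inequality,
\[
\|x_j\|^2\le C\big(a_j(x_j)+\|u_j\|_{L^2}^2+1\big).
\]
For $j\ge i$, Sobolev's inequality gives $\|u_j-u_i\|_{L^2}\le C|Z_i|^{1/3}\|u_j-u_i\|_{H^1}$. Testing with $x_j-(u_i,0)$ gives $a_j(x_j)\le C_i\|x_j\|$. Fixing a large $i$, we see that $x_j$ is bounded.

Now fix a test state with finitely many nonzero auxiliary variables. For large $i$, the terms that change after step $i$ contribute at most $C$ times its norm on a set of measure $C|Z_i|$. Hence the weak limit of $x_j$ is a solution for the limit device, and it satisfies \eqref{eq:perfect}.
\end{proof}

\section{Cloak construction with an ideal lining}

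In this section we construct a perfect device with an ordinary network. We first write the background in $\Omega$ as an extended network. We then transmit its inputs along thin rods of regular material.

For $\lambda\ge1$, a \emph{rod} is the box $K=[-1,1]^2\times[-\lambda-4,\lambda+4]$ with density one. Its stiffness is $\sC_0$ where $|x_3|>\lambda$, and elsewhere
\[
\sC e:e=\lambda\,\sC_0(AeA):(AeA),\qquad A=\operatorname{diag}(1,1,\lambda).
\]
Its \emph{caps} are the parts where $|x_3|>\lambda+2$. Its \emph{ports} $P^\pm$ are the balls of radius $\frac14$ at the centres of the caps.

Let $V$ be the space of $v\in H^1(\R^3)$ which outside $K$ equal $\sum_{\ell(Q)<1}\chi_QR_Qv$, the cubes being those of $\R^3\setminus K$. Let $I_0$ be the corresponding projection onto $V$. These fields vanish outside a box $Z$ lying within a bounded distance of $K$. The \emph{lined rod} has the form $\cL_Z(b+v)$, where $b\in\cR$, $v\in V$, and $Z\setminus K$ carries the background. Thus the rod sits in an ideal rigid sleeve with motion $b$.

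We use copies of the rod scaled by a small dyadic number $r$, which amounts to replacing $\omega$ by $\omega r$. For small frequency, Korn's and Poincar\'e's inequalities give $\cL_Z(v)\ge c\|v\|_{H^1}^2$ on $V$, uniformly in $\lambda$. We take $\cL_Z$ as the inner product of $V$. Completing the square gives $v_b\in V$, linear in $b$, with
\begin{equation}\label{eq:sleeve}
\cL_Z(b+v)=\beta(b)+\cL_Z(v-v_b),\qquad \beta(b)=-\big(\omega^2+O(\omega^4)\big)\int_Z|b|^2 .
\end{equation}

\begin{lem}\label{lem:rod}
There are $\alpha$, independent of $\lambda$ and of the small frequency, and maps $F^\pm:V\to\ell^2$ such that
\[
|F^\pm v|\le\|v\|_{L^2(P^\pm)},\qquad F^\pm v_b=0,\qquad F^+(F^-)^*=\lambda^{-\alpha}\Theta^\alpha .
\]
\end{lem}

\begin{proof}
Let $Y_l$ be spanned by the pressure waves $\nabla\psi$, where $\psi$ is a regular spherical wave of degree $1,\dots,l$ about the centre of $P^+$. Its dimension is at least $l^2$. The basis waves are orthogonal on concentric balls and, at small frequency, have norms comparable to those of the gradients of solid harmonics. Hence $\|f\|_{H^1(2P^+)}\le e^{Cl}\|f\|_{L^2(P^+)}$ on $Y_l$.

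Let $f\in Y_l$ with $\|f\|_{L^2(P^+)}=1$, and let $u=Gf\in V$ be the displacement produced by the force $f1_{P^+}$. Then $\cL_Z(u)\le C$. Take a cutoff $\chi$ supported in $2P^+$ and equal to one on $\frac32P^+$. We have $1=\cL_Z(u,\chi f)-\cL_Z(\chi u,f)$, and only terms containing $\nabla\chi$ survive. Therefore
\begin{equation}\label{eq:low}
\|u\|_{H^1(2P^+\setminus\frac32P^+)}\ge e^{-Cl}.
\end{equation}

We claim that the left side is at most $C\lambda^C\|u\|_{L^2(P^-)}^{\vartheta}$, with $C$ and $\vartheta>0$ independent of $\lambda$. In the middle part of the rod put $\hat u(y)=\lambda Au(Ay)$. That part becomes a fixed cube, and its form becomes
\[
\int\sC_0e(\hat u):e(\hat u)-\omega^2\lambda^{-1}|A^{-1}\hat u|^2 .
\]
We thus have three fixed boxes carrying uniformly elliptic systems with constant coefficients. On the two flat interfaces, $\hat u=\lambda Au$. This condition is preserved by cutoffs and tangential translations. So Caccioppoli's inequality holds across the interfaces for all tangential derivatives, uniformly in $\lambda$.

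Iterating this inequality shows that the Cauchy data are analytic on a fixed complex neighbourhood of the centre of each interface, with bound $C\lambda^C$. By the Cauchy--Kovalevskaya and Holmgren theorems, the solution on either side extends holomorphically to a fixed complex ball, where it is controlled by its Cauchy data. The data on the two sides differ by factors between $\lambda^{-C}$ and $\lambda^C$. The three-ball inequality for analytic functions, along a chain of boundedly many balls, now proves the claim. With \eqref{eq:low} we get
\[
\|Gf\|_{L^2(P^-)}\ge(\lambda e^l)^{-C}.
\]

Choose normalized $f_m\in Y_l$ successively, as follows. We require $f_m$ to be orthogonal on $P^+$ to all $v_b$. We require $Gf_m$ to be orthogonal on $P^-$ to all $v_b$ and to $Gf_1,\dots,Gf_{m-1}$. These are $m+11$ conditions, so $l\le C\sqrt m$ suffices. With $g_m=\|Gf_m\|_{L^2(P^-)}$, set
\[
(F^-v)_m=\frac1{g_m}\int_{P^-}Gf_m\cdot v,\qquad
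(F^+v)_m=\frac{\lambda^{-\alpha}e^{-\alpha\sqrt m}}{g_m}\int_{P^+}f_m\cdot v .
\]
For large $\alpha$ these maps have the stated properties.
\end{proof}

A \emph{junction} consists of at most three rod ends and a form $t^2+\gamma(t,\xi)$. Here $t$ is a scalar variable, $\xi$ is the list of the signals $F^\pm v$ at these ends, and $\|\gamma\|$ is less than a small fixed constant. The rods have sizes comparable to one number $r$. Their distances from each other are comparable to $r$, and large enough that the boxes $Z$ are well separated. The rest of the system may depend on $t$ and on the sleeve motions, but not on the fields $v$, except through the junctions at the other ends of the rods.

\begin{lem}\label{lem:comp}
Let $N$ be large. Each of the following can be replaced by an extended network, so that every solution gives a new solution with the same values elsewhere:
\begin{itemize}
\item[(i)] the background in $\Omega$;
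\item[(ii)] the form of a junction, its caps, and the linings near them.
\end{itemize}
In {\rm(ii)} the caps become part of $\cO$, and all inputs lie within distance $Cr$ of them. The constants $C$ and $k_0$ are independent of $N$ and $\lambda$.
\end{lem}

\begin{proof}
Let $Q$, $R_Q$ and $I$ refer to the new open set. In (i) put $b=0$ and let $I_0$ be the identity. In (ii) each rod has its own field $u=b+v$. In both cases
\begin{equation}\label{eq:split}
u=b+I_0(Iu-b)+\sum_QH_Qu,\qquad H_Qu=I_0\big(\chi_Q(u-R_Qu)\big).
\end{equation}
In (ii), $H_Qu=0$ unless $Q$ is within $Cr$ of a cap, because elsewhere in the lining the old and new cubes coincide.

Fix $Q$ and scale it to unit size. Let $P=Q^3$. If $Q^5$ meets a port, add to $P$, for each rod of the junction, a connected union of boundedly many cubes which contains a neighbourhood of its port and a cube where $u=b$. Let $P_s$, $0\le s\le s_0$, be the $s$-neighbourhood of $P$ in the maximum norm, with $s_0$ small and fixed. Put $D_s=\int_{P_s}|e(u)|^2$, and add $t^2$ if the ports are included. Then $\|\nabla H_Qu\|^2\le CD_0$. If the ports are included, $|\gamma|$ is at most a small multiple of $D_0$.

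We claim that every $m$-dimensional space of solutions on which $D_0$ is definite contains a nonzero element with
\begin{equation}\label{eq:width}
D_0\le Ce^{-c\sqrt m}D_{s_0}.
\end{equation}
Let $\delta$ be dyadic and let $s$ be a multiple of $\delta$. Impose the following linear conditions.
\begin{itemize}
\item The sleeve motions and $t$ vanish.
\item The projection of $u$ onto $\cR$ vanishes on each $\delta$-cube of the layer $P_{s+\delta}\setminus P_s$, and on each of boundedly many small cubes that cover $P_s$ and lie in it.
\item The variables of the old lining cubes of side at least $c\delta$ vanish, if their cutoffs meet the layer.
\end{itemize}
There are at most $C\delta^{-2}$ conditions. Test the equation with $I_0(\chi u)$, where $\chi$ falls from one to zero in the middle of the layer. This field equals $u$ on $P_s$ and vanishes outside $P_{s+\delta}$. Korn's inequality bounds its energy in the layer and absorbs the mass term. We obtain $D_s\le C(D_{s+\delta}-D_s)$ on a subspace of codimension at most $C\delta^{-2}$.

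Choose $\delta$ comparable to $m^{-1/2}$ so that this codimension is at most $m/2$. Since $D_{s+\delta}\ge D_s$ on the whole space, the minimax principle gives $\det D_{s+\delta}\ge(1+c)^{m/2}\det D_s$. Multiplying over the layers gives $\det D_{s_0}\ge e^{cm^{3/2}}\det D_0$ for large $m$. This proves \eqref{eq:width}.

On solutions we therefore have a singular value expansion
\[
H_Qu=\sum_m\sigma_m\,\phi_{Q,m}(u)\,e_{Q,m},\qquad \sigma_m=\sigma_{Q,m}\le Ce^{-c\sqrt m}.
\]
The fields $e_{Q,m}$ are admissible, are supported near $Q$, and have orthonormal gradients. The functionals $\phi_{Q,m}$ are orthonormal for $D_{s_0}$, and we extend them to all states by orthogonal projection. Introduce variables $\eta_{Q,m}$ and set
\[
\tilde u=b+I_0(Iu-b)+\sum_{Q,m}\sigma_m^{1/2}\eta_{Q,m}e_{Q,m}.
\]
The new form is the old one evaluated at $\tilde u$, plus
\begin{equation}\label{eq:pen}
\sum_{Q,m}\big|\eta_{Q,m}-\sigma_m^{1/2}\phi_{Q,m}(\tilde u)\big|^2+\sum_Q\|R_Qu-R_Q\tilde u\|_Q^2 .
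\end{equation}
In (ii), the last sum runs over the cubes within $Cr$ of the rod. Given a solution, take $\eta_{Q,m}=\sigma_m^{1/2}\phi_{Q,m}(u)$. Then $\tilde u=u$ by \eqref{eq:split}, and every square in \eqref{eq:pen} vanishes. So the new state is a solution.

Let $\zeta_Q$ consist of the $\eta_{Q,m}$ with $m\le N^2$, and call the others $\eta'$. When $\eta'=0$, the strain energy of $\tilde u$, the junction form and \eqref{eq:pen} give nonnegative static terms. They control $\zeta$, $t$ and the differences of the $R_Q$. By (a) and (b) this part is a network.

The remaining part is $|\eta'|^2$ plus local terms bounded by
\[
C|\sigma^{1/2}\eta'|\big(|\sigma^{1/2}\eta'|+E^{1/2}+\epsilon\|R_Q\|_Q\big),
\]
where $E$ is a sum of boundedly many of those static terms. As readings take a small fixed multiple of orthonormal coordinates for $E$ and for $\epsilon^2\|R_Q\|_Q^2$. There are $O(N^2)$ of them per cube, and subtracting their squares leaves a network. As free inputs take the $N$ interleaved subsequences of $\eta'_Q$. The $m$th entry of each has original index at least $Nm$, so it carries a weight at most $Ce^{-c\sqrt N\sqrt m}$. Since $\sqrt N\gg\theta$, we obtain \eqref{eq:ext}.
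\end{proof}

We can now write down a first perfect device. Apply Lemma~\ref{lem:comp}(i). All but finitely many Whitney cubes of $\Omega$ are also Whitney cubes of the shell $\Omega\setminus\bar D$. Move the variables of the others, as auxiliary variables, to one cube of the shell, together with their inputs. This increases $k_0$ and the number of inputs per cube by factors independent of $N$. Fill $D$ with the background. On the cubes close to $\partial D$ use $\cL(Iu)$, with no coupling to the preceding variables. Zero is a solution of this separate part. By (c), the result is a perfect device with an extended network. The next lemma confines its inputs to smaller and smaller sets.

\begin{lem}\label{lem:step}
For a fixed large $N$, this device is the first of a sequence satisfying the hypotheses of Lemma~\ref{lem:limit}.
\end{lem}

\begin{proof}
We describe one step. Make each input $y_i$ the root of a binary tree of depth at most $C\log N$. For each nonzero $X_{ij}$, identify an unused leaf of the $i$th tree with an unused leaf of the $j$th, and call that vertex a \emph{joint}. Delete the unused branches.

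Draw the tree of an input at $Q$ inside $Q^{k_0+1}$, each edge being a path of boundedly many segments parallel to the axes. Count the corners as vertices. There are at most $N^C$ segments per cube, and in $\R^3$ such segments do not meet when in general position. By choosing coordinates successively on a fine grid, we may assume that they have length at least $N^{-C}\ell(Q)$. We may also assume that they are that far apart, unless they meet at right angles at a vertex.

Lay a lined rod of size $r=N^{-p}\ell(Q)$ along each segment, stopping short of the vertices so that these become junctions. Here $p$ is a large integer independent of $N$. Take the sleeve motion $b$ of the rod to be $R_Q$. Add the form $\cL_Z(b+v)-\beta(b)$, which by \eqref{eq:sleeve} equals $\|v-v_b\|_V^2$.

We next replace the last sum in \eqref{eq:ext} by forms at the vertices. Let $F$ send the fields $v$ to all their signals, and recall that $Fv_b=0$. Write $FF^*=\Gamma_0+\Gamma_1$. The operator $\Gamma_0$ acts on each rod end separately. By Lemma~\ref{lem:rod}, $\Gamma_1$ exchanges the two ends of each rod with the factor $\tau=\lambda^{-\alpha}\Theta^\alpha$. For a small fixed $\nu$, let $M$ be the sum of the forms
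\[
2\nu\Big\langle y_i,\sum\xi_{\rm out}\Big\rangle,\qquad
2\nu\Big\langle\xi_{\rm in},\sum\xi_{\rm out}\Big\rangle,\qquad
\langle Y_{ij}\xi,\xi'\rangle
\]
at roots, inner vertices and joints respectively, with $\|Y_{ij}\|\le\nu$. Here ``in'' denotes the rod leading to the root. The operator $M'=M(1-\Gamma_0M)^{-1}$ is symmetric and small, and it acts on each vertex separately. Regard $y$ and $Fv$ as complementary components of one vector. Then
\begin{equation}\label{eq:schur}
\begin{split}
\min_v\big(\|v\|^2+M'(y+Fv)\big)&=\langle M'(1+FF^*M')^{-1}y,y\rangle\\
&=\langle M(1+\Gamma_1M)^{-1}y,y\rangle .
\end{split}
\end{equation}
Expand the last inverse in its Neumann series. The operator $M$ neither reflects a signal nor passes it between two outgoing rods. So the only paths that contribute run from a root through one joint to a root. Hence \eqref{eq:schur} is the sum over the joints of $\langle Y_{ij}\Pi y_i,\Pi'y_j\rangle$, where $\Pi$ and $\Pi'$ are the products of $-\nu\tau$ along the two branches. These are diagonal. Since $\lambda\le N^C$, their entries are in modulus at least those of $\Theta^{C(\log N)^2}$. Therefore
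\[
Y_{ij}=(\Pi')^{-1}\Theta^\theta X_{ij}\Theta^\theta\Pi^{-1}
\]
has norm at most $\nu$ for large $N$. With this choice, minimizing over the rods returns exactly the old form.

At a root with a free input, minimize $|y_i|^2+M'$ over $y_i$. This leaves a small form in the signals. At a root with a reading $t_0$, introduce a new scalar $t$ and use
\[
(t-\sqrt2t_0)^2+t^2=t_0^2+2(t-t_0/\sqrt2)^2 .
\]
By the first identity in \eqref{eq:schur}, there is a small form $\gamma$ with
\[
\min_t\big((t-\sqrt2t_0)^2+t^2+\gamma(t,\xi)\big)=t_0^2+M'(t_0,\xi).
\]
Put $(t-\sqrt2t_0)^2$ into the network; it is a static term plus a minor one. At the other vertices add an uncoupled $t^2$. Every vertex is now a junction, and we apply Lemma~\ref{lem:comp}(ii) to each.

The new open set is the old one minus the rods without their caps. In each old cube $Q$ choose a new cube $\tilde Q$ at distance at least $N^{-C}\ell(Q)$ from the segments, and give it the old variables. For every other new cube $W\subset Q$ not occurring in \eqref{eq:pen}, add $\|R_W-R_{\tilde Q}\|_W^2$. Solutions extend by making these squares vanish. Condition (a) now holds. By \eqref{eq:sleeve}, the term $-\beta(b)$ removes the old mass of $Z$ up to a minor term, and $\cL_Z$ restores it. So by (b) the mass terms have the form required in \eqref{eq:net}. We have obtained a new perfect device.

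The new inputs lie within $Cr$ of the junctions, and so do all changes made at later steps, apart from the rewriting of terms that involve cubes there. For large $p$, these neighbourhoods have at most half the volume of the cubes that carried the old inputs. They also avoid the cubes $\tilde Q$, and chains of at most $N^C$ new cubes joining neighbouring $\tilde Q$. Thus a network term is rewritten at most once, at the step after its creation. When it is created, its bounds depend only on $N$ and on the first device. The same is true of the bounds on the rods. Taking these neighbourhoods for the sets $Z_j$ completes the proof.
\end{proof}

Lemmas~\ref{lem:limit} and~\ref{lem:step} give the result of this section.

\begin{thm}\label{thm:ideal}
There is a perfect device whose lining is a network of the form \eqref{eq:net}.
\end{thm}

\section{Finite realization of the ideal lining}

In this section we replace a network by regular material. We use the following theorem of \cite{CS}, in the form given in \cite{GMO}. \emph{Given finitely many distinct points in $\R^3$, every nonnegative quadratic form in their displacements that vanishes on rigid motions is the minimal energy of a finite network of springs. The internal nodes may be taken in any neighbourhood of the convex hull of the points.}

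A \emph{mechanism} is a finite massless assembly of rigid Lipschitz bodies with disjoint closures, joined by elastic parts. Each elastic part has a constant nonnegative stiffness tensor with all the symmetries.

\begin{lem}\label{lem:mech}
Let $n$ rigid bodies border a connected open set. Let $E$ be a nonnegative form on $\cR^n$ whose kernel is the diagonal $\cR$. Then $E$ is a limit of the minimal energies of mechanisms attached to these bodies inside that set. Finitely many such mechanisms can be placed there disjointly.
\end{lem}

\begin{proof}
In a small ball choose three noncollinear points for each body. Their displacements determine its motion. Composing $E$ with linear left inverses gives a form to which the quoted theorem applies. Regard each internal node as a small rigid body, and tie it to the first body by a weak isotropic tube. This changes the minimal energy arbitrarily little and makes it continuous in the data. We may then perturb the nodes so that no springs cross.

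Replace a spring with direction $d$ by a thin cylinder with energy density $c(d\cdot e(u)d)^2$. Between rigid ends $R$ and $R'$, its minimal energy is a weighted average of $(d\cdot(R-R'))^2$ over the cross-section. With $c$ suitably scaled, this tends to the energy of the spring as the cylinder becomes thin. Finally join each given body to its three points by thin rigid arms. In $\R^3$ the arms and tubes can avoid each other and the cylinders.
\end{proof}

Fix a small dyadic $h$. In each Whitney cube $Q$ of $\cO$ place the concentric \emph{core} $K_Q=(1-h)Q$, and let $\cO'=\cO\setminus\bigcup K_Q$. We write $W$ for the Whitney cubes of $\cO'$. The \emph{terminals} of $Q$ are those $W$ whose cutoffs meet $\partial Q$. Their sides are comparable to $h\ell(Q)$. Denote their variables by $w=(w_W)$, and put $\|w\|^2=\sum\|w_W\|_W^2$.

For each terminal choose a dyadic square $J_W\subset\partial K_Q$ of side $ch\ell(Q)$, within distance $Ch\ell(Q)$ of $W$. Take these squares well separated. For each dyadic $J\subset J_W$, let $W_J$ be a cube containing the point at height $\ell(J)$ above the centre of $J$. These cubes form a tree, to whose top we attach $W$. On $\cO'$ we use the network
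\begin{equation}\label{eq:gap}
\cL_{\cO'}(Iu)+\kappa_1\sum_J\|R_{W_J}-R_{{\rm parent}(W_J)}\|_{W_J}^2,
\end{equation}
with background coefficients. The part of \eqref{eq:gap} belonging to $Q\setminus K_Q$, together with $\cL_{K_Q}$, is the form $a_Q$ of the \emph{block} $Q$. The block has \emph{response} $T$ if for every $w$ there is a field $u$ with these terminal values such that $a_Q(u,u')=T(w,w')$ for all $u'$.

Scale $Q$ to unit size, so that $\omega^2$ becomes $\epsilon$. Let $H(w,v)$ be the minimum of the part of $a_Q$ outside the core, when $u$ equals a rigid motion $v_W$ on each $J_W$. Let $H^0$ be the same minimum without mass, and put $H_f(w)=\min_vH^0(w,v)$. Then
\begin{equation}\label{eq:H}
H^0(w,w)\le C_0\|w\|^2,\qquad H^0(w,v)\ge c\kappa_1\|w-v\|^2,
\end{equation}
with $C_0$ and $c$ independent of $h$ and $\kappa_1$. For the first bound, use a field equal to $w_W$ around the tree over $J_W$ and cut off nearby. For the second, let $f_j=\sum R_{W_J}1_J$, summed over the squares of generation $j$ in $J_W$. Then $\|f_{j+1}-f_j\|_{L^2}^2$ is at most $C2^{-j}h$ times the tree sum in \eqref{eq:gap}, and $f_j$ tends to the trace $v_W$. Sum in $j$, and note that a rigid motion is determined by its values on a square.

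The gap has thickness $O(h)$. So for small $h$, Korn's and Poincar\'e's inequalities show that $H$ is well defined and that $\frac12H^0-\|w\|^2\le H\le H^0$. Set $\kappa=4C_0$, and fix $\kappa_1$ large in terms of $\kappa$. Write $H+\|w\|^2$ in the variables $w$ and $w-v$. By \eqref{eq:H} and the Cauchy--Schwarz inequality, the part quadratic in $w-v$ dominates the other two. Hence the mixed block $H_{wv}$ is invertible, and $H_{ww}\ge\kappa+3$. \emph{The bounds of the network \eqref{eq:gap} are now fixed. They depend neither on $h$ nor on the network being replaced.}

\begin{lem}\label{lem:block}
Let $|T(w)|\le(\kappa+1)\|w\|^2$.
\begin{itemize}
\item[(i)] Some regular medium in $K_Q$ gives the block the response $T$.
\item[(ii)] Suppose also that $T=T^0+O(\epsilon)$, where $T^0$ has kernel $\cR$ and $T^0-H_f$ is positive definite modulo $\cR$. Suppose that $T(R)=-\epsilon\int_Q|R|^2+O(\epsilon^2|R|^2)$ for $R\in\cR$. Then for small $\epsilon$, the bounds on the medium and on the map $w\mapsto u$ depend only on $h$ and on the constants in these assumptions.
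\end{itemize}
\end{lem}

\begin{proof}
Put
\[
\Phi=H_{vw}(H_{ww}-T)^{-1}H_{wv}-H_{vv}.
\]
Then $H_{vv}+\Phi$ is positive definite and $\min_v(H(w,v)+\Phi(v))=T(w)$. Place a small rigid cube in $K_Q$ behind each $J_W$. We first realize $\Phi$ by a mechanism attached to these cubes and to some heavy rigid bodies.

Let $L$ be a linear map from $v$ to $\cR$ which is the identity on the diagonal. Suspend a body with motion $b$ and inertia form $\mathcal J$ by a positive definite energy $S(b-Lv)$. Eliminating $b$ gives $\Psi(Lv)$, where
\begin{equation}\label{eq:res}
\Psi^{-1}=S^{-1}-(\epsilon\mathcal J)^{-1}.
\end{equation}
Every invertible symmetric $\Psi$ arises in this way if the body is heavy enough. The forms $\Psi(Lv)$ span all quadratic forms in $v$, as one sees by polarizing in $L$. Thus in (i) we may write $\Phi=E+\sum\Psi_j(L_jv)$, with $E\ge0$ having kernel $\cR$. By splitting terms we may assume that each $\Psi_j$ is invertible.

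In (ii) one body suffices. Let $\Phi^0$ be defined from $H^0$ and $T^0$ as $\Phi$ was from $H$ and $T$. That formula gives zero when $T^0$ is replaced by $H_f$. By monotonicity of inversion, $\Phi^0\ge0$ with kernel $\cR$. Also $\Phi=\Phi^0+O(\epsilon)$. For $w=R$ the minimizing $v$ is $R+O(\epsilon)$, so
\[
\Psi(R):=\Phi(R)=T(R)-H(R,R)+O(\epsilon^2)=-\epsilon\mathcal J_0(R)+O(\epsilon^2),
\]
where $\mathcal J_0(R)=\int_{K_Q}|R|^2$. Define $L$ by $\Phi(v,R)=\Psi(Lv,R)$. Then $L$ is bounded, and $E=\Phi-\Psi(L\,\cdot)$ is uniformly positive modulo its kernel $\cR$. Take the body to be $0.9K_Q$. It carries a positive density with the same moments up to order two as $K_Q$, namely a product of even quadratic polynomials. Multiply this density by $1-C_1\epsilon$. Then \eqref{eq:res} gives
\[
S^{-1}=\frac{C_1}{1-C_1\epsilon}\,\mathcal J_0^{-1}+O(1),
\]
which is uniformly positive and bounded for a large fixed $C_1$ and small $\epsilon$.

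In both cases the required static energy $E+\sum S_j(b_j-L_jv)$ is definite modulo $\cR$. In (ii) it ranges over a compact set of such forms, and only finitely many gap geometries occur. By Lemma~\ref{lem:mech}, such a set lies in the interior of the cone generated by finitely many fixed mechanisms. We obtain the energy exactly by multiplying their stiffnesses by positive numbers, which can be chosen to depend continuously on it.

We now make the materials regular. For large $\mu$, give the rigid parts the stiffness $\mu\sC_0$, and add $\mu^{-1}\sC_0$ throughout $K_Q$. Use the density $\mu^{-2}$ outside the heavy bodies. In (ii), correct the heavy density by $O(\mu^{-2})$ so that the total inertia is unchanged.

Static minima with prescribed terminal values converge to the ideal ones as $\mu\to\infty$. For the upper bound, extend an almost optimal ideal field to $K_Q$. For the lower bound, a field of bounded energy is within $O(\mu^{-1/2})$ in $H^1$ of one that is rigid on each rigid part, by Korn's inequality and extension. The light parts contribute $O(\mu^{-1})$ to the mass term. The same argument therefore applies with the mass term, and with a load $\int\varrho u\cdot R$, whenever the static energy dominates the mass. The convergence is uniform for parameters in compact sets. In (ii) the domination holds because $\epsilon$ is small. In (i) it holds once the mean motions of the heavy bodies are also prescribed, and these are then eliminated by an invertible finite system. So the response $T_\mu$ tends to $T$.

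In (ii) we need a stronger norm, namely that of the form $(w,R)\mapsto T(w+R/\epsilon)$. Shifting the field by $R/\epsilon$ gives
\[
T_\mu(w+R/\epsilon)=\min_u\Big(a_Q(u)-2\int_Q\varrho\,u\cdot R\Big)-\epsilon^{-1}\int_Q\varrho|R|^2,
\]
where $u$ has terminal values $w$. The last term equals its ideal value. Hence $T_\mu\to T$ in this norm too, uniformly in $\epsilon$.

Finally, carry out the construction continuously for all $T'$ in a small closed ball about $T$, using the stronger norm in (ii). For one large $\mu$, the map $T'\mapsto T+T'-T'_\mu$ sends this ball into itself. At a Brouwer fixed point, $T'_\mu=T$. In (ii), both the radius and $\mu$ are uniform.
\end{proof}

It remains to choose responses for which the blocks, taken together, reproduce the given network.

\begin{lem}\label{lem:round}
Let a device have the network \eqref{eq:net}, and let $h$ be small in terms of $k$ and $\Lambda$. The cores can be filled with a regular medium so that every solution gives a solution for the network \eqref{eq:gap}, with the same values outside $\cO$. There is $\epsilon_0=\epsilon_0(k,\Lambda,h)>0$ such that, in cubes with $\epsilon<\epsilon_0$, the bounds on the medium depend only on $k,\Lambda,h$.
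\end{lem}

\begin{proof}
Write $q_S=E_Q+m_Q$ for the term supported on $S=Q^k$, and let $n_S$ be the number of cubes in $S$. On each face shared by two cubes of $S$, we record all the variables of $S$, as follows. Choose disjoint patches in the interior of that face, of size comparable to it, one for each variable. Modify $\sum\chi_QR_Q$ smoothly near the patches, so that near each it equals the variable recorded there. A coordinate $\zeta$ of $\zeta_{Q'}$ is recorded as $R_{Q'}+\ell(Q')^{-1/2}\zeta\,(1,0,0)$. Let $\iota z$ be the terminal values of this field.

Fix $Q$, of unit size. On its terminals, $\iota z$ depends only on the variables of the sets $S$ containing $Q$, and it determines them. Each patch meets about $h^{-2}$ terminals, so $\|\iota z\|\ge ch^{-1/2}|z|$. For arbitrary $w$, decompose orthogonally
\[
w=\iota y_Q+d_Q,\qquad \|d_Q\|\le\|w\|,\quad |y_Q|\le Ch^{1/2}\|w\| .
\]
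Define network variables $\pi w$ by letting $(\pi w)_Q$ be the $Q$-component of $y_Q$. Two adjacent cubes of $S$ see the same $w$ on their common face. Their vectors $y$ therefore differ on $S$ by a linear function of their vectors $d$. Summing along paths in $S$, we get
\begin{equation}\label{eq:copies}
(y_Q-\pi w)|_S=\sum_{Q'\subset S}L^S_{Q,Q'}d_{Q'},\qquad\|L^S_{Q,Q'}\|\le Ch^{1/2}.
\end{equation}
With $\hat R_Q$ the rigid part of $(\pi w)_Q$, set
\[
T_Q(w)=\sum_{S\supset Q}\frac1{n_S}\Big(q_S(y_Q)-2\sum_{Q'\subset S}q_S(y_Q,L^S_{Q',Q}d_Q)\Big)-\omega^2\int_Q|\hat R_Q|^2+\kappa\|d_Q\|^2 .
\]
If $w=\iota z$, then $y_Q=z$ and $d_Q=0$. So \eqref{eq:copies} gives, for every $w'$,
\begin{equation}\label{eq:repro}
\sum_QT_Q(\iota z,w')=\mathcal N(z,\pi w').
\end{equation}

We check the hypotheses of Lemma~\ref{lem:block}. First, $|T_Q(w)|\le(\kappa+Ch)\|w\|^2$. Next, the part $T_Q^0$ obtained by dropping the mass and minor terms satisfies
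\[
T_Q^0(w)\ge c|y_Q^\circ|^2+(\kappa-Ch)\|d_Q\|^2 .
\]
The field defining $\iota y_Q$ has strain at most $C|y_Q^\circ|$. This remains true after it is made rigid near each $J_W$ and interpolated. The gap has volume $O(h)$, so by \eqref{eq:korn} and \eqref{eq:H},
\[
H_f(w)\le Ch|y_Q^\circ|^2+2C_0\|d_Q\|^2 .
\]
Thus $T_Q^0-H_f$ is uniformly positive modulo $\cR$ for small $h$. Finally, for rigid $w$ we have $d_Q=0$ and $y_Q^\circ=0$, and the minor terms are $O(\epsilon^2)$.

Apply Lemma~\ref{lem:block}(ii) to the cubes with $\epsilon<\epsilon_0$, and Lemma~\ref{lem:block}(i) to the finitely many others. Given a solution with variables $z$, put in each block the field with terminal values $\iota z$. The result differs from the old displacement by an element of $H^1_0(\cO)$. For a new test field $u'$, the variables $\pi w'$ differ from $(R_Qu',0)$ by a square summable sequence, by Korn's inequality. So they belong to an old test state with the same displacement outside $\cO$. By \eqref{eq:repro}, the new field is a solution.
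\end{proof}

Apply Lemma~\ref{lem:round} repeatedly. After the first round, the network is always of the type \eqref{eq:gap}. Hence one $h$ and one $\epsilon_0$ serve for all later rounds. Each round reduces both $|\cO|$ and the size of the largest cube by a factor $O(h)$. So only finitely many cubes, over all rounds, have $\epsilon\ge\epsilon_0$, and the media in all the cores obey common bounds. Lemma~\ref{lem:limit} applies with $Z_j=\cO_j$. We have proved the following.

\begin{thm}\label{thm:finite}
In a perfect device, a network \eqref{eq:net} can be replaced by a regular medium in $\cO$ so that the device remains perfect.
\end{thm}

Theorems~\ref{thm:ideal} and~\ref{thm:finite} together prove Theorem~\ref{thm:main}.

\section{Some discussion on the cloaking scheme}

In the schemes of \cite{KOVW,LLS,HL}, the error tends to zero only as the material parameters degenerate. Here the contrast is large but fixed. The error left by one generation of parts is cancelled exactly by finer parts, drawn from the same bounded range of materials. No curved change of variables is made, so the obstruction of \cite{YG} does not arise. The only transformation used is the linear one in Lemma~\ref{lem:rod}, which preserves the symmetries of the stiffness tensor.

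The medium is anisotropic and has structure at arbitrarily small scales. By \eqref{eq:perfect} it violates unique continuation, as rough coefficients are known to do for scalar equations \cite{Mil}. We have not estimated the contrast, and we make no claim about fabrication. The proof uses three dimensions to keep rods and arms apart.

Finally, Theorem~\ref{thm:main} cannot hold for one medium on a band of frequencies. Take $U=d\,e^{i\omega d\cdot x/c_p}$, a plane pressure wave with unit direction $d$ and speed $c_p$. The solution of \eqref{eq:navier} in $\Omega$ with these boundary values is meromorphic in $\omega$, and it equals the constant $d$ at $\omega=0$. Its restriction to $D$ can therefore vanish only for a discrete set of frequencies.

\end{document}
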